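\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{remark}{Remark}
\newtheorem*{lemma}{Main Lemma}
\newtheorem*{alemma}{Algebraic Lemma}
\newtheorem*{main}{Theorem $1'$}
\newcommand{\grad}{\nabla}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Schauder estimates for solutions of the $\sigma_k$ curvature equation and of the Calabi--Yau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local derivative estimates for the $\sigma_k$ curvature equation are usually obtained by differentiating the equation, and so depend on derivatives of the prescribed curvature. We prove estimates that need no such derivatives, for all $2\le k\le n$ and any background metric. A bounded curvature gives a $C^{1,1/(2k-1)}$ estimate, and this exponent is sharp. A positive Dini continuous curvature gives a bound on second derivatives, and a positive $C^\alpha$ curvature gives a $C^{2,\alpha}$ estimate. The proofs rest on a maximum principle for three points on a geodesic. The same principle shows that on any compact K\"ahler manifold the solution of the Calabi--Yau equation is $C^{2,\alpha}$ as soon as the prescribed volume form is $C^\alpha$.
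\end{abstract}

\section{Introduction and Statements of the results}

Let $(M^n,g_0)$ be a Riemannian manifold with $n\ge3$, and fix $2\le k\le n$. We study the regularity of a conformal metric $g=e^{2w}g_0$ satisfying
\begin{equation}\label{1}
\sigma_k(g^{-1}\circ A_g)=K(x),
\end{equation}
or
\begin{equation}\label{2}
\sigma_k(g_0^{-1}\circ A_g)=f(x),
\end{equation}
when the positive functions $K$ and $f$ are \emph{not differentiable}. Here
\begin{equation}\label{trans}
\begin{split}
A_g&=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big)\\
&=A_{g_0}-\grad^2w+dw\otimes dw-\frac12|\grad w|^2g_0
\end{split}
\end{equation}
is the Schouten tensor, and $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues. A solution is \emph{admissible} if $w\in C^2$ and, at each point, $A_g$ lies in the convex cone $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$. Equation \eqref{1} is the case $f=Ke^{2kw}$ of \eqref{2}. All derivatives, norms and eigenvalues are taken with respect to $g_0$.

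These equations were introduced by Viaclovsky \cite{V1}, and their use in geometry began with Chang, Gursky and Yang \cite{CGY}. In blow-up analysis one often has no control of the derivatives of $K$. For $n=4$ and $k=2$, Han \cite{H} showed that local upper bounds and the Harnack inequality survive in that situation. We show that the Schauder estimates survive as well, for all $n$ and $k$.

A \emph{modulus} is a continuous, concave, nondecreasing function $\mu$ on $[0,\infty)$ with $\mu(0)=0$. It is \emph{Dini} if $\int_0^1\mu(t)\,dt/t<\infty$. A function $\psi$ has modulus $\mu$ if $|\psi(x)-\psi(y)|\le\mu(\operatorname{dist}(x,y))$. In the local statements, $B_r$ is the Euclidean ball of radius $r$ in $\mathbb R^n$, $g_0$ is any smooth metric on $\overline{B_2}$, and constants may depend on $n$, $k$ and $g_0$.

\begin{theorem}\label{local}
Let $w$ be an admissible solution of \eqref{2} on $B_2$, with $f\le\bar f$ for a constant $\bar f$.
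\begin{enumerate}
\item[(i)] We have $\|\grad w\|_{C^{1/(2k-1)}(B_1)}\le C(\bar f)$.
\item[(ii)] If $\ln f$ has modulus $\mu$, then $\|\grad w\|_{C^{\beta}(B_1)}\le C(\bar f,\mu,\beta)$ for every $0<\beta<1$.
\item[(iii)] If moreover $\mu$ is Dini, then $\sup_{B_1}|\grad^2w|\le C(\bar f,\mu)$.
\item[(iv)] If $\ln f\in C^\alpha(B_2)$, $0<\alpha<1$, then
\[
\|\grad w\|_{C^{1,\alpha}(B_1)}\le C\big(\alpha,\|\ln f\|_{C^\alpha(B_2)}\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent in (i) cannot be raised. Take $g_0=|dx|^2$ and
\[
e^{-w}=v=1+p(x_1)+\epsilon(x_2^2+\dots+x_n^2),\qquad p''=2\epsilon+\epsilon^{1-k}\chi(\epsilon^{\frac12-k}x_1),
\]
where $p(0)=p'(0)=0$ and $\chi\ge0$ is smooth, is supported in $[0,1]$ and has integral $1$. For small $\epsilon$ we have $|\grad v|^2/2v\le\epsilon$ on $B_2$. So $vA_g=\grad^2v-(|\grad v|^2/2v)g_0$ is diagonal, with first entry in $[\epsilon,C\epsilon^{1-k}]$ and all other entries in $[\epsilon,2\epsilon]$. Thus $w$ is admissible and $f\le C$. But $\partial_1v$ changes by more than $\epsilon^{1/2}$ across a slab of width $\epsilon^{k-1/2}$.
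\end{remark}

For the geometric equation \eqref{1} the result reads as follows.

\begin{main}
The conclusions of Theorem~\ref{local} hold for admissible solutions of \eqref{1}, with $K$ in place of $f$. The constants in (i)--(iii) depend in addition on an upper bound for $w$, and the constant in (iv) on a bound for $|w|$.
\end{main}

\begin{remark}
When $n=4$, $k=2$ and $g_0$ is flat, \cite[Theorem 1]{H} bounds $w$ from above in the interior in terms of $\sup K$ and the volume, provided $\int Ke^{4w}$ is small. Under those same hypotheses Theorem $1'$ gives a $C^{1/3}$ bound for $\grad w$. It gives a bound for $\grad^2w$ if $\ln K$ is also Dini continuous. Our local estimates are a priori estimates for $C^2$ solutions. We do not treat the $W^{2,2}$ solutions or the $L^p$ data also considered in \cite{H}.
\end{remark}

Both theorems will be deduced from

\begin{proposition}\label{cond}
In Theorem~\ref{local}, assume also that $|\grad w|\le G$ on $B_2$. Then (i)--(iii) hold on $B_{1/2}$, with constants depending also on $G$. They depend on $g_0$ only through a lower bound for its eigenvalues and bounds for finitely many derivatives of its coefficients.
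\end{proposition}

One consequence is that \eqref{2} can be solved with H\"older data.

\begin{theorem}\label{exist}
Let $(M,g_0)$ be closed and connected, with $A_{g_0}\in\Gamma_k^+$. For every positive $f\in C^\alpha(M)$, $0<\alpha<1$, there are a constant $c>0$ and an admissible $w\in C^{2,\alpha}(M)$ with $\sigma_k(g_0^{-1}\circ A_g)=cf$.
\end{theorem}

The method also settles the corresponding question for the Calabi--Yau equation
\begin{equation}\label{cy}
(\omega+i\partial\bar\partial u)^m=e^{f}\omega^m,\qquad \omega+i\partial\bar\partial u>0 .
\end{equation}

\begin{theorem}\label{kahler}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $m$.
\begin{enumerate}
\item[(i)] If $u\in C^2(M)$ solves \eqref{cy} and $f$ has a Dini modulus $\mu$, then the real Hessian satisfies $|\grad^2u|\le C(M,\omega,\mu)$.
\item[(ii)] If $f\in C^\alpha(M)$, $0<\alpha<1$, and $\int_Me^f\omega^m=\int_M\omega^m$, then \eqref{cy} has a solution $u\in C^{2,\alpha}(M)$, and
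\[
\|u-\inf u\|_{C^{2,\alpha}}\le C(M,\omega,\alpha,\|f\|_{C^\alpha}).
\]
\end{enumerate}
\end{theorem}

We now compare these statements with earlier work. Global second derivative estimates for \eqref{1} are due to Viaclovsky \cite{V2}, and local ones to Guan and Wang \cite{GW}. They were extended in \cite{LL,Ch,W,Li}, and to strong solutions in \cite{DN}. In these papers the gradient estimates use one derivative of the right hand side and the Hessian estimates use two. When $k=n$ the equation is of Monge--Amp\`ere type. For the related equations of optimal transportation, $C^{1,\beta}$ estimates were proved by Loeper \cite{Lo}, the exponent $1/(2n-1)$ was found by Liu \cite{Liu}, and the Schauder estimate is due to Liu, Trudinger and Wang \cite{LTW}. Like Caffarelli's theory \cite{Ca}, those results use convexity properties that have no counterpart for $k<n$. To our knowledge Theorem~\ref{local} is new for all $2\le k<n$, even when $g_0$ is flat.

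Equation \eqref{cy} was solved for smooth $f$ by Yau \cite{Y}. Chen and He \cite{CH} obtained classical solutions for $f\in W^{1,p}$ with $p>2m$. For $f\in C^\alpha$, the $C^{2,\alpha}$ estimate was known under an additional assumption on $u$: a bound for its Hessian \cite{DZZ}, for its Laplacian \cite{YW}, or for its $C^{1,\beta}$ norm with $\beta$ close to $1$ \cite{LLZ}. Theorem~\ref{kahler} removes that assumption. We know of no earlier proof of this.

Our arguments never differentiate the equation. They compare its values at three points. A \emph{triple} consists of a point $z$, a unit vector $e$ at $z$, and numbers $a,b>0$. We put
\[
x=\exp_z(ae),\quad y=\exp_z(-be),\quad l=a+b,\quad\tau=ab,\quad\lambda=b/l .
\]
Tangent spaces along the geodesic are identified by parallel transport. For any function or tensor field $T$ we write
\[
[T]=\lambda T(x)+(1-\lambda)T(y)-T(z).
\]
We will often use the identities
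\begin{equation}\label{id}
\lambda a=(1-\lambda)b=\frac\tau l,\quad \lambda a^2=(1-\lambda)\tau,\quad(1-\lambda)b^2=\lambda\tau,\quad\lambda(1-\lambda)l^2=\tau .
\end{equation}
By concavity, if $\psi$ has modulus $\mu$, then
\begin{equation}\label{mod}
|[\psi]|\le\mu(2\tau/l)\le\mu(\sqrt\tau).
\end{equation}
For a symmetric tensor $S$ we abbreviate $S(\xi,\xi)$ to $S(\xi)$, and $|S|$ is its Hilbert--Schmidt norm. For a function $\varphi$ we write $\varphi_\xi=\langle\grad\varphi(z),\xi\rangle$.

\begin{lemma}
Let $v$ and $\rho=e^\varphi$ be $C^2$ functions. Suppose that
\[
\Phi=[v]-\Psi(\tau\rho(z))
\]
has a local maximum at a triple with $l\le1$, and that $\Psi$ is $C^2$ near $s=\tau\rho(z)$, with $\Psi'>0\ge\Psi''$. Let $X,Y,Z$ be the Hessians of $v$ at $x,y,z$. Evaluating $\rho$ and $\varphi$ at $z$, set
\begin{gather*}
\Lambda=\rho\Psi'(s),\qquad\theta=-\frac{s\Psi''(s)}{\Psi'(s)},\qquad\kappa=\frac{a^2+b^2}{\tau},\\
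P=|\grad v(x)|+|\grad v(y)|,\qquad H=(1-\lambda)|X|+\lambda|Y|,\\
E=2l|\grad\varphi|+\tau(|\grad^2\varphi|+|\grad\varphi|^2).
\end{gather*}
Then the following hold, with constants depending only on bounds for $g_0$ near the geodesic.
\begin{enumerate}
\item[(a)] $\grad v(x)-\grad v(y)=2l\Lambda e+O(l^2P)$ and $[\grad v]=\tau\Lambda\grad\varphi+O(\tau P)$.
\item[(b)] Whenever $|\xi|\le1$ and $l|\eta|\le1$,
\begin{multline*}
\lambda X(\xi+a\eta)+(1-\lambda)Y(\xi-b\eta)-Z(\xi)\\
\le\tau\Lambda\big\{\grad^2\varphi(\xi)+\varphi_\xi^2+4\varphi_\xi\langle e,\eta\rangle+2|\eta|^2\big\}
+C\tau(H+\Lambda+P+P|\eta|).
\end{multline*}
\item[(c)] $Z(e)\ge\Lambda(2-E)$ and $[\grad^2v](e)\le\Lambda(E-\kappa\theta)$.
\end{enumerate}
\end{lemma}

Part (c) is the essential one. If $\Psi$ is strictly concave, the Hessian at the middle point exceeds the average of the Hessians at the two ends, in one direction, by a fraction $\theta$ of its size. This raises $\sigma_k$ by a factor $1+c\theta$, however degenerate the equation is. So $\theta$ cannot be much larger than the oscillation of $\ln f$ at scale $\sqrt\tau$. Integrating this condition on $\Psi$ leads to the Dini integral.

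The function $[v]$, with $\lambda$ variable, is the concavity function of Korevaar \cite{Ko} and Kennington \cite{Ke}. The idea of gaining from a strictly concave comparison function comes from the two point method of Ishii and Lions \cite{IL}. Second differences were used for the complex Monge--Amp\`ere equation by Bedford and Taylor \cite{BT}. The weight in the proof of Theorem~\ref{kahler} is that of \cite{Y}. The blow-up argument for the gradient bound follows \cite{Li,W}.

\section{Proofs}

We first deduce Theorems~\ref{local}, $1'$ and \ref{exist} from Proposition~\ref{cond}. Next come the Main Lemma and an algebraic inequality, and last Proposition~\ref{cond} and Theorem~\ref{kahler}. By \eqref{trans}, in terms of $v=e^{-w}$ equation \eqref{2} reads
\begin{equation}\label{W}
\sigma_k(W)=v^kf,\qquad W=vA_g=\grad^2v-hg_0+vA_{g_0},\qquad h=\frac{|\grad v|^2}{2v}.
\end{equation}
Recall that $\sigma_k^{1/k}$ is concave and increasing on $\Gamma_k^+$, and that $|S|\le\tr S$ for $S\in\Gamma_2^+$.

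\begin{proof}[Proof of Theorems~\ref{local} and $1'$]
By rescaling and covering, the radii of the balls play no role. So for (i)--(iii) it suffices to bound $|\grad w|$ on $B_{3/2}$ in terms of $\bar f$.

We use the Liouville theorem of Y.Y. Li \cite{Li}: \emph{a locally Lipschitz function $w$ on $\mathbb R^n$ is constant if $A_{e^{2w}|dx|^2}\in\partial\Gamma_k^+$ in the viscosity sense.} The hypothesis means that the tensor of any $C^2$ function touching $w$ from below lies in $\overline{\Gamma_k^+}$ at the contact point, and that the tensor of one touching from above lies outside $\Gamma_k^+$.

If the gradient bound fails, there are solutions $w_j$ for which the maximum of $(\frac74-|x|)|\grad w_j(x)|$ over $\overline{B_{7/4}}$ tends to infinity. Let it be attained at $x_j$, and put
\[
G_j=|\grad w_j(x_j)|,\qquad \tilde w_j(x)=w_j(x_j+x/G_j)-w_j(x_j).
\]
On balls exhausting $\mathbb R^n$, the functions $\tilde w_j$ satisfy $|\grad\tilde w_j|\le2$ and $|\grad\tilde w_j(0)|=1$. They solve \eqref{2} with right hand sides at most $G_j^{-2k}\bar f\to0$. The background metrics, which are the pullbacks of $G_j^2g_0$, subconverge smoothly to a constant metric. By Proposition~\ref{cond}(i), a subsequence of $\tilde w_j$ converges in $C^1_{loc}$. Comparison at nearby contact points shows that the limit satisfies the hypothesis of the Liouville theorem. Its gradient at $0$ is nonzero, a contradiction.

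For (iv), normalize $w(0)=0$. By (iii), $W$ is bounded on interior balls, and $\sigma_k(W)$ has a positive lower bound. So $W$ stays in a compact subset of $\Gamma_k^+$. There $\sigma_k^{1/k}$ agrees with a concave uniformly elliptic operator, namely the infimum of its tangent planes over a slightly larger compact set. The lower order terms in \eqref{W} are Lipschitz functions of $x$. The Evans--Krylov and Caffarelli estimates \cite[Theorems 6.6 and 8.1]{CC} then bound $v$ in $C^{2,\gamma}$ for some $\gamma>0$.

If $\gamma<\alpha$, linearize the equation about the Hessian at a point $x_0$. We find that a constant coefficient elliptic operator applied to $v$ equals a constant plus $O(|x-x_0|^{\gamma'})$, where $\gamma'=\min(\alpha,2\gamma)$. The pointwise Schauder estimate gives a $C^{2,\gamma'}$ bound. After finitely many steps we reach $\alpha$.

For Theorem $1'$, apply (i) with $f=Ke^{2kw}$. This gives an interior Lipschitz bound for $w$. Hence $\ln f$ has modulus $\mu(t)+Ct$ in the interior, and (ii)--(iv) apply.
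\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
For $0<\epsilon\le1$ and $0\le t\le1$, consider
\[
\sigma_k(g_0^{-1}\circ A_g)=f^t\sigma_k(g_0^{-1}\circ A_{g_0})^{1-t}e^{-\epsilon w}.
\]
At $t=0$ it is solved by $w=0$. At any admissible solution the linearization is invertible from $C^{2,\alpha}$ to $C^\alpha$, by the maximum principle. Evaluating at the extrema of $w$ gives $\epsilon|w|\le C$. So the right hand side lies between positive constants, and Theorem~\ref{local}(i) bounds $\grad w$. Part (iv) then bounds $\grad w$ in $C^{1,\alpha}$, uniformly in $t$ and $\epsilon$.

The continuity method gives a solution $w_\epsilon$ at $t=1$. Along a sequence $\epsilon\to0$, the functions $\epsilon w_\epsilon$ tend to a constant, and $w_\epsilon-\inf w_\epsilon$ converges in $C^2$ to the required solution.
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Let $z(t)=\exp_z(t\xi)$, and let $e(t)$ be the parallel transport of $e+t\eta$ along this curve. Put $c(t,r)=\exp_{z(t)}(re(t))$. The points $c(t,a)$, $z(t)$, $c(t,-b)$ come from a triple with the same $\lambda$, and with $\tau$ replaced by $\tau|e+t\eta|^2$.

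Let $U(r)=\partial_tc(0,r)$ and $V(r)=\grad_t\partial_tc(0,r)$. For $|\xi|\le1$, $l|\eta|\le1$ and $-b\le r\le a$, we claim that
\begin{equation}\label{UV}
U(r)=\xi+r\eta+O\big(r^2(|\xi|+|r\eta|)\big),\qquad V(r)=rV_0+O\big(r^2(1+|\eta|)\big),
\end{equation}
where $V_0$ is bounded and independent of $r$. The first formula holds because $U$ is the Jacobi field with initial data $(\xi,\eta)$. For the second, note that $V(r)$ is a quadratic form in $(\xi,r\eta)$ whose coefficients depend smoothly on the vector $re$. The coefficients vanish when that vector is zero, as one sees in normal coordinates at $z$. Expanding them to first order in $r$ gives \eqref{UV}.

The first derivative of $\Phi$ in $t$ vanishes, so
\[
\lambda\langle\grad v(x),U(a)\rangle+(1-\lambda)\langle\grad v(y),U(-b)\rangle-\langle\grad v(z),\xi\rangle
=\tau\Lambda\big(\varphi_\xi+2\langle e,\eta\rangle\big).
\]
Take first $\xi=0$ and then $\eta=0$. By \eqref{id} and \eqref{UV} we obtain (a).

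The second derivative is nonpositive. Since $\Psi''\le0$, this gives
\begin{multline*}
\lambda X(U(a))+(1-\lambda)Y(U(-b))-Z(\xi)\\
+\lambda\langle\grad v(x),V(a)\rangle+(1-\lambda)\langle\grad v(y),V(-b)\rangle\\
\le\tau\Lambda\big\{\grad^2\varphi(\xi)+\varphi_\xi^2+4\varphi_\xi\langle e,\eta\rangle+2|\eta|^2\big\}.
\end{multline*}
Replacing $U(r)$ by $\xi+r\eta$ costs at most $C(\lambda a^2|X|+(1-\lambda)b^2|Y|)=C\tau H$. The terms containing $V$ add up to
\[
\frac\tau l\langle\grad v(x)-\grad v(y),V_0\rangle+O\big(\tau P(1+|\eta|)\big),
\]
and by (a) the first summand is $O(\tau(\Lambda+P))$. This proves (b).

For (c) we slide the three points, one at a time, along the geodesic. First move $z$ by $t$, keeping $x$ and $y$ fixed. Then $\lambda v(x)+(1-\lambda)v(y)$ is affine in $t$, and $\tau$ becomes $\tau+(a-b)t-t^2$. The second derivative test and $\Psi''\le0$ give
\[
Z(e)\ge\Lambda\big\{2-2(a-b)\varphi_e-\tau(\grad^2\varphi(e)+\varphi_e^2)\big\}\ge\Lambda(2-E).
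\]
Next let $\Phi_0$ be the maximum value, and vary $a$ alone. The function
\[
l(\Phi-\Phi_0)=bv(x)+av(y)-(a+b)\big\{v(z)+\Phi_0+\Psi(ab\rho)\big\}
\]
has a local maximum, equal to zero. Hence $bX(e)\le2b\rho\Psi'+lb^2\rho^2\Psi''$. Since $\rho^2\Psi''=-\theta\Lambda/\tau$, this is the first of the inequalities
\[
\lambda X(e)\le2\lambda\Lambda-\theta\Lambda\frac{b^2}{\tau},\qquad
(1-\lambda)Y(e)\le2(1-\lambda)\Lambda-\theta\Lambda\frac{a^2}{\tau}.
\]
The second follows by varying $b$. Adding them and subtracting the bound for $Z(e)$ proves (c).
\end{proof}

\begin{alemma}
There is $c=c(n,k)>0$ such that, for $B\in\Gamma_k^+$ and $N\ge0$,
\begin{align}
\sigma_k(B+N)&\ge\sigma_k(B)\big(1+c|N|/|B|\big),\label{A1}\\
\sigma_k(B+N)&\ge c\,\delta^{k-1}|B+N|\qquad\text{if }N\ge\delta I,\ \delta>0.\label{A2}
\end{align}
\end{alemma}

\begin{proof}
Let $\nu_1\ge\dots\ge\nu_n$ be the eigenvalues of $B$, and let $\nu'=(\nu_2,\dots,\nu_n)$. The smallest eigenvalue of $\partial\sigma_k/\partial B$ is $\sigma_{k-1}(\nu')>0$.

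We recall the inequality $\nu_1\sigma_{k-1}(\nu')\ge c\,\sigma_k(B)$, see \cite{CW}. Since $\sigma_k(B)=\nu_1\sigma_{k-1}(\nu')+\sigma_k(\nu')$, it is clear if $\sigma_k(\nu')\le0$. Otherwise $\nu'\in\Gamma_k^+$, and Newton's inequalities give $\sigma_k(\nu')\le C\sigma_1(\nu')\sigma_{k-1}(\nu')\le C\nu_1\sigma_{k-1}(\nu')$.

Now $N\ge n^{-1/2}|N|\,\xi\otimes\xi$ for some unit vector $\xi$, and $\sigma_k$ is affine in rank one directions. This proves \eqref{A1}.

For \eqref{A2}, put $B'=B+N-\delta I\in\Gamma_k^+$. Expanding in powers of $\delta$,
\[
\sigma_k(B'+\delta I)\ge\delta^{k-1}\tr B'+\delta^k\ge c\,\delta^{k-1}\tr(B+N)\ge c\,\delta^{k-1}|B+N|.\qedhere
\]
\end{proof}

Inequality \eqref{A1} is what distinguishes $\sigma_k$ among concave operators. It fails for $\sigma_2/\sigma_1$, and the Hessian equation for that quotient has singular solutions with H\"older data \cite{JL}.

\begin{proof}[Proof of Proposition~\ref{cond}]
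Normalize $w(0)=0$, so that $v$, $1/v$ and $|\grad v|$ are bounded. Since $|W|\le\tr W$, we have
\begin{equation}\label{lap}
|\grad^2v|\le\Delta v+C .
\end{equation}
Let $\theta:(0,1)\to(0,\frac12]$ be continuous with $\inf\theta>0$. It will be chosen below, and the constants in Steps 1--3 do not depend on it. Define $\Psi_0$ by $\Psi_0(0)=0$ and
\[
\Psi_0'(s)=\exp\int_s^1\theta(t)\,\frac{dt}t\quad(s<1),\qquad\Psi_0'(s)=1\quad(s\ge1).
\]
Then $\Psi_0$ is concave, $s\le s\Psi_0'\le\Psi_0\le2s\Psi_0'$, and $\Psi_0(s)/s\to\infty$ as $s\to0$. On $B_1$ put $\rho=e^\varphi=(1-|z|^2)^{-2}$, so that $|\grad\varphi|^2+|\grad^2\varphi|\le C\rho$.

Fix $l_0\le1$ such that geodesics of length $l_0$ starting in $B_1$ stay in $B_{3/2}$. Let
\[
L=\sup\frac{[v]}{\Psi_0(\tau\rho(z))},
\]
the supremum being over all triples with $z\in B_1$ and $l\le l_0$. Our aim is to bound $L$, so we assume it is large.

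\medskip
\emph{Step 1: the extremal triple.} Since $v\in C^2$, the quotient $[v]/\tau$ is bounded. Hence the ratio defining $L$ tends to zero as $\tau\to0$ or $|z|\to1$, and $L$ is attained. Take $\Psi=L\Psi_0$ and use the notation of the Main Lemma at the extremal triple. Then
\[
\Lambda\ge L\rho,\qquad\tau\Lambda\le[v]\le2\tau\Lambda .
\]
The Lipschitz bound for $v$ and \eqref{mod} give $[v]\le C\tau/l$. Therefore $l\le C/\Lambda$ and
\begin{equation}\label{small}
\sqrt s\le l\sqrt\rho\le C/L .
\end{equation}
In particular $l<l_0$ and $s<1$. So the Main Lemma applies, and its $\theta$ is $\theta(s)$. We have $E\le C(l\sqrt\rho+s)$, and $l/\sqrt\tau\le l^2/2\tau\le\kappa$. Thus
\begin{equation}\label{E}
E\le C/L,\qquad E\le C\kappa\sqrt s .
\end{equation}

\emph{Step 2: the Hessians at the ends.} Take $\xi=0$ and $|\eta|=1/l$ in (b). By \eqref{id},
\[
(1-\lambda)X+\lambda Y\le C(\Lambda+l^2H)g_0 .
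\]
Taking the trace and using \eqref{lap}, we get $H\le C(\Lambda+l^2H)$, so $H\le C\Lambda$. Put
\[
B=\lambda W(x)+(1-\lambda)W(y)\in\Gamma_k^+ .
\]
Both $\lambda/(1-\lambda)$ and its inverse are at most $\kappa$. Hence
\begin{equation}\label{B}
|B|\le\kappa H+C\le C\kappa\Lambda .
\end{equation}

\emph{Step 3: the Hessian in the middle.} Put
\[
N=W(z)-B=-[\grad^2v]+[h]g_0-[vA_{g_0}].
\]
Part (b) with $\eta=0$ gives $[\grad^2v]\le C\tau\Lambda\rho\,g_0$. Expand $A_{g_0}$ to first order along the geodesic. Using \eqref{id} and $|v(x)-v(y)|\le Cl$, we find
\[
[vA_{g_0}]=[v]A_{g_0}(z)+O(\tau)=O(\tau\Lambda).
\]
The term $[h]$ will absorb these errors. Since $\grad v=-v\grad w$, we have the identity
\begin{multline*}
h(x)-h(z)=-\langle\grad w(z),\grad v(x)-\grad v(z)\rangle-\tfrac12|\grad w(z)|^2\big(v(x)-v(z)\big)\\
+\tfrac12v(x)|\grad w(x)-\grad w(z)|^2,
\end{multline*}
and likewise with $y$ in place of $x$. Averaging the two,
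\[
[h]\ge c\lambda(1-\lambda)|\grad w(x)-\grad w(y)|^2-C\big(|[\grad v]|+|[v]|\big).
\]
By (a), $|\grad w(x)-\grad w(y)|\ge c\,l\Lambda$ and $|[\grad v]|\le C\tau\Lambda\sqrt\rho$. So $[h]\ge c\tau\Lambda^2-C\tau\Lambda\sqrt\rho$. As $\Lambda\ge L\rho$ and $L$ is large, we conclude that $[h]g_0-[vA_{g_0}]\ge0$ and
\begin{equation}\label{N1}
N\ge c\tau\Lambda^2g_0 .
\end{equation}
From (c) and \eqref{E} we also obtain
\begin{equation}\label{N2}
N(e)\ge\kappa\Lambda\big(\theta(s)-C\sqrt s\big),\qquad |W(z)|\ge Z(e)-C\ge\Lambda .
\end{equation}

\emph{Step 4: bounded $f$.} Choose $\theta\equiv\frac{k-1}{2k-1}$. Then $\Lambda=L\rho s^{-\theta}\ge L\tau^{-\theta}$. By \eqref{A2}, \eqref{N1} and \eqref{N2},
\[
C\bar f\ge\sigma_k(W(z))\ge c(\tau\Lambda^2)^{k-1}\Lambda\ge cL^{2k-1}.
\]
Thus $L\le C(\bar f)$. Taking $a=b=t$, we get
\begin{equation}\label{diff}
v(\exp_zte)+v(\exp_z(-te))-2v(z)\le Ct^{1+\beta}\qquad(z\in B_{3/4},\ 2t\le l_0),
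\end{equation}
with $\beta=1/(2k-1)$.

\medskip
\emph{Step 5: continuous $f$.} For $0<\delta<\frac14$, choose
\[
\theta(s)=\min\Big\{\tfrac12,\ \delta+C_1\big(\mu(\sqrt s)+\sqrt s\big)\Big\},
\]
where $C_1$ is a large constant. Suppose $L\ge L_0(C_1,\mu)$. Then by \eqref{small} the minimum equals its second entry at the extremal triple. For large $C_1$, \eqref{B} and \eqref{N2} give $|N|/|B|\ge c\,\theta(s)$. By \eqref{A1} and the concavity of $\ln\sigma_k$,
\[
\ln\sigma_k(W(z))\ge\lambda\ln\sigma_k(W(x))+(1-\lambda)\ln\sigma_k(W(y))+c\,\theta(s).
\]
Using \eqref{W}, \eqref{mod} and $\tau\le s$, we find
\[
c\,\theta(s)\le-[\ln f+k\ln v]\le\mu(\sqrt s)+C\sqrt s .
\]
Here $c$ and $C$ do not depend on $C_1$, so this is false once $C_1$ is fixed large enough. Hence $L\le L_0$, independently of $\delta$.

Letting $\delta\to0$, we get $[v]\le L_0\Psi_0(\tau\rho)$ for all our triples, where $\Psi_0$ now corresponds to $\delta=0$. Since $\theta(s)\to0$ as $s\to0$, \eqref{diff} holds for every $\beta<1$. If $\mu$ is Dini, then $\Psi_0'(0)<\infty$ and \eqref{diff} holds with $\beta=1$. This bounds $\grad^2v$ from above, and \eqref{lap} gives (iii).

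\medskip
\emph{Step 6: from \eqref{diff} to a $C^{1,\beta}$ bound.} Let $z\in B_{2/3}$, and let $T_z$ be the first order Taylor polynomial of $v$ at $z$ in the coordinates of $\mathbb R^n$. By \eqref{diff}, the difference quotients $(v(\exp_zte)-v(z))/t$ at $t$ and at $t/2$ differ by at most $Ct^\beta$ from above. Summing over dyadic $t$ gives
\begin{equation}\label{taylor}
v(y)\le T_z(y)+C|y-z|^{1+\beta}\qquad\text{for $y$ near $z$}.
\end{equation}
Now let $z\in B_{1/2}$ and let $r$ be small. The function $\psi=T_z+C(8r)^{1+\beta}-v$ is nonnegative on $B_{8r}(z)$. It satisfies $\psi(z)\le Cr^{1+\beta}$, and $\Delta\psi\le C$ by \eqref{lap}. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, its mean over $B_{2r}(z)$ is at most $Cr^{1+\beta}$.

For $y\in B_r(z)$, average \eqref{taylor}, based at $y$, over $B_r(y)$. This shows that $\psi(y)$ exceeds the mean of $\psi$ over $B_r(y)$ by at most $Cr^{1+\beta}$. Therefore $|v-T_z|\le Cr^{1+\beta}$ on $B_r(z)$, which proves (i) and (ii).
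\end{proof}

\begin{proof}[Proof of Theorem~\ref{kahler}]
Let $g_0$ be the K\"ahler metric, $J$ the complex structure, and $n=2m$. For a symmetric tensor $S$, put $S^J(\xi)=\frac12(S(\xi)+S(J\xi))$. Then \eqref{cy} says that
\[
g_u=g_0+(\grad^2u)^J>0,\qquad\det g_u=e^{2f},
\]
where $\det$ is the real determinant relative to $g_0$. Note that $J$ commutes with parallel transport.

\medskip
\emph{Proof of (i).} Normalize $\inf u=0$. Looking at the extrema of $u$, we see that $f$ vanishes somewhere, so $\mu$ controls $\sup|f|$. We use Ko{\l}odziej's theorem \cite{Kol,DD}: \emph{there is $\gamma\in(0,1)$ such that $\|u\|_{C^\gamma}\le C$, where $\gamma$ and $C$ depend only on $(M,\omega)$ and $\|e^f\|_{L^2}$.}

Let $\varphi=Du$ and $\rho=e^\varphi\ge1$, where the constant $D\ge1$ will be fixed in Step 2. Constants that may depend on $D$ are written $C_D$. Let $L$ be the maximum over $M$ of $\rho^{-1}$ times the largest eigenvalue of $\grad^2u$. We assume that $L$ is large, depending on all the other constants, and derive a contradiction.

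Since $\Delta u>-n$, we have $|\grad^2u|\le CL\rho$ with $C=C(n)$. Put $G=\sup|\grad u|$ and $r_0=L^{-1/(2-\gamma)}$. Taylor's formula along geodesics of length $r_0$ gives
\begin{equation}\label{G}
G\le C_Dr_0^{\gamma-1},\qquad\text{hence}\qquad G/L\le C_Dr_0,\qquad G^2/L\le C_Dr_0^\gamma .
\end{equation}

\emph{Step 1: the extremal triple.} With a constant $C_1$ to be fixed in Step 4, let
\[
\theta(s)=C_1\mu(\sqrt s)+s^{\gamma/4},\qquad\Psi'(s)=\frac L4\exp\Big(-\int_0^s\theta(t)\frac{dt}t\Big),\qquad\Psi(0)=0 .
\]
Because $\mu$ is Dini, there is $l_0\le1$, independent of $L$, such that $L/8\le\Psi'(\tau\rho)\le L/4$ for all triples with $l\le l_0$.

On these triples consider $\Phi=[u]-\Psi(\tau\rho(z))$. It extends continuously by zero to $\tau=0$. At the point and in the direction realizing $L$, we have $[u]/\tau\to L\rho/2$ as $a=b\to0$. So $\Phi$ has a positive maximum, attained with $a,b>0$. At that triple $L\rho/8\le\Lambda\le L\rho/4$, and $\tau\Lambda\le\Psi(s)<[u]$.

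By \eqref{mod}, $[u]\le2G\tau/l$ and $[u]\le C\tau^{\gamma/2}$. With \eqref{G}, this yields
\begin{equation}\label{ks}
l\le C_Dr_0,\qquad lG\le C_Dl^\gamma,\qquad\tau\Lambda\le C\tau^{\gamma/2}\le Cl^\gamma .
\end{equation}
For large $L$ it follows that $l<l_0$, so the Main Lemma applies with $v=u$. It also follows that $DlG$ is small, and that $G+D^2G^2\le\Lambda$. In particular $\rho(x),\rho(y)\le2\rho(z)$. Hence
\[
|X|+|Y|+|Z|\le C(n)\Lambda,\qquad E\le C_Dl^\gamma .
\]

\emph{Step 2: a matrix inequality.} Define a linear map of $T_zM$ by
\[
Q\xi=-\tfrac12\big(\varphi_\xi\,e-\varphi_{J\xi}\,Je\big).
\]
It commutes with $J$, and $|Q\xi|\le DG|\xi|$. For $\eta=Q\xi$, the expression in braces in (b) equals
\[
\grad^2\varphi(\xi)+\tfrac12\big(\varphi_{J\xi}^2-\varphi_\xi^2\big).
\]
Average (b) over the pairs $(\xi,Q\xi)$ and $(J\xi,JQ\xi)$. The gradient terms in the braces cancel, and what remains is $(\grad^2\varphi)^J(\xi)=D(g_u(z)-g_0)(\xi)$. Also, by \eqref{id},
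\[
\lambda|\xi+aQ\xi|^2+(1-\lambda)|\xi-bQ\xi|^2=|\xi|^2+\tau|Q\xi|^2\le(1+\tau\Lambda)|\xi|^2 .
\]
Define the positive definite form
\[
B(\xi)=\lambda\,g_u(x)(\xi+aQ\xi)+(1-\lambda)\,g_u(y)(\xi-bQ\xi).
\]
We have shown that
\[
B\le(1+D\tau\Lambda)\,g_u(z)+(C_0-D)\tau\Lambda\,g_0,
\]
where $C_0\ge1$ depends only on $g_0$. Fix $D=C_0$. Then
\[
N=(1+D\tau\Lambda)\,g_u(z)-B\ge0,\qquad |B|\le C(n)\Lambda .
\]

\emph{Step 3: a lower bound for $N$.} Part (c) gives
\[
[\grad^2u](e)\le\Lambda(C_Dl^\gamma-\kappa\theta).
\]
Part (b) with $\xi=Je$ and $\eta=0$ gives
\[
[\grad^2u](Je)\le C_D\tau\Lambda^2\le C_D\Lambda l^\gamma .
\]
The form $N$ differs from $-[g_u]=-[\grad^2u]^J$ by at most $C_D\Lambda(lG+\tau\Lambda)$. So by \eqref{ks},
\[
N(e)\ge\Lambda\big(\tfrac12\kappa\theta-C_Dl^\gamma\big).
\]
Now $\kappa\theta\ge(l^2/2\tau)\,\tau^{\gamma/4}\ge\frac12l^{\gamma/2}$, and $l$ is small. Hence $N(e)\ge\frac14\kappa\theta\Lambda\ge\frac12\theta\Lambda$.

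\medskip
\emph{Step 4: the contradiction.} For large $L$ we have $\theta\le1$. By \eqref{A1} with $k=n$,
\[
2f(z)+n\ln(1+D\tau\Lambda)=\ln\det(B+N)\ge\ln\det B+c\,\theta,\qquad c=c(n)>0 .
\]
We have $\ln\det(I+rQ)=r\tr Q+O(r^2D^2G^2)$ for $|r|\le l$. The linear terms for $r=a$ and $r=-b$ cancel in the weighted average, by \eqref{id}. So the concavity of $\ln\det$ gives
\[
\ln\det B\ge2\lambda f(x)+2(1-\lambda)f(y)-C\tau\Lambda .
\]
Combining these inequalities with \eqref{mod} and \eqref{ks}, we obtain
\[
c\big(C_1\mu(\sqrt s)+s^{\gamma/4}\big)\le-2[f]+C_D\tau\Lambda\le2\mu(\sqrt s)+C_Ds^{\gamma/2}.
\]
Fix $C_1=2/c$. Then $c\,s^{\gamma/4}\le C_Ds^{\gamma/2}$. This is impossible for large $L$, because $0<s\le C_Dr_0^2$. Thus $L$ is bounded, and (i) follows.

\medskip
\emph{Proof of (ii).} Approximate $f$ uniformly by smooth functions $f_j$, bounded in $C^\alpha$, with $\int e^{f_j}\omega^m=\int\omega^m$. By Yau's theorem \cite{Y} there are smooth solutions $u_j$ with $\inf u_j=0$. By (i) their Hessians are uniformly bounded, so the metrics $g_{u_j}$ are uniformly equivalent to $g_0$.

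On this range the operator $S\mapsto\det(g_0+S^J)^{1/n}$ is smooth, concave and uniformly elliptic. The argument given for Theorem~\ref{local}(iv) therefore bounds $u_j$ in $C^{2,\alpha}$; see also \cite{DZZ,YW}. A subsequence converges in $C^2$ to a solution of \eqref{cy} with the stated bound.
\end{proof}

\end{document}
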